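\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand\kk{\Bbbk}
\newcommand\Z{\mathbb{Z}}
\newcommand\OO{\mathbb{O}}
\newcommand\f{\mathbf{f}}
\newcommand\B{\mathbf{B}}
\newcommand\Ud{\dot{\mathbf{U}}}
\newcommand\UU{\mathfrak{U}}
\newcommand\bi{\mathbf{i}}
\newcommand\bj{\mathbf{j}}
\newcommand\Tate{\widehat{H}}
\newcommand\FFr{\mathbf{Fr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\im}{im}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

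\title{Quantum Frobenius and the $p$-canonical basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift Lusztig's quantum Frobenius map at a prime root of unity to a 2-functor in every symmetric Kac-Moody type. Previously such a lift was available only for $\mathfrak{sl}_2$. The 2-functor is given by Tate cohomology for the translation of dots. We also prove that the kernel of the quantum Frobenius map of order $\ell$ is spanned by a subset of the $p$-canonical basis whenever $\ell$ is a power of $p$. This fails for the canonical basis. The proofs use graded triangular bases to carry translation symmetry from Cartan algebras to irreducible modules.
\end{abstract}

\maketitle

\section{Introduction}

Lusztig's {\em quantum Frobenius map} \cite[Ch.~35]{Lu} sends a quantum group at a root of unity onto an essentially classical enveloping algebra. Since quantum groups are Grothendieck rings of Kac-Moody 2-categories \cite{KL3,Rou}, one would like to know which functor lies behind this map. Qi \cite{Qi} found an answer for $\mathfrak{sl}_2$ at a prime root of unity. As far as we know, the problem has remained open in higher rank. A related question, raised by McGerty \cite{McG}, is whether the Frobenius map respects the canonical basis. Baumann \cite{Ba} showed that it does not, already in types $A_5$ and $D_4$. Here we construct a Frobenius functor in all symmetric types, and we show that the kernel of the Frobenius map is compatible with the $p$-canonical basis.

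Fix a finite loop-free quiver with vertex set $I$. Fix also a weight lattice $X$ with linearly independent simple roots $\alpha_i$ and linearly independent coroots $h_i$. Let $\f$ and $\Ud$ be Lusztig's $\Z[q,q^{-1}]$-forms of the half and of the modified quantum group. A {\em monomial} in $\f$ is a product of divided powers $\theta_i^{(n)}$. A monomial in $\Ud$ is a product of divided powers $E_i^{(n)}$ and $F_i^{(n)}$ followed by an idempotent $1_\lambda$. For $\ell\geq 2$, with $\phi_\ell$ the cyclotomic polynomial, let
$$
\OO_\ell:=\Z[q,q^{-1}]/(\phi_\ell(q^2)),\qquad
X^*:=\{\lambda\in X\:|\:\langle h_i,\lambda\rangle\in\ell\Z\text{ for all }i\}.
$$

\begin{definition}
A monomial is {\em $\ell$-divisible} if all of its exponents $n$ are multiples of $\ell$ and, in the case of $\Ud$, its weight $\lambda$ lies in $X^*$. The remaining monomials span two-sided ideals $K_\ell\subset\OO_\ell\otimes\f$ and $\dot K_\ell\subset\OO_\ell\otimes\Ud$.
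\end{definition}

The Frobenius map $\Fr$ kills these ideals and divides the exponents of a divisible monomial by $\ell$. Its target is the algebra $\f$ or $\Ud^*$ for the datum $(X^*,\ell\alpha_i,h_i/\ell)$, with parameter specialized to $q^{\ell^2}\in\OO_\ell$. Lusztig constructed $\Fr$ under mild restrictions. We state our results in terms of $K_\ell$ and $\dot K_\ell$, so these restrictions play no role.

Let $\UU$ be the Kac-Moody 2-category of the quiver over an algebraically closed field $\kk$ of characteristic $p>0$. Its indecomposable 1-morphisms give the {\em $p$-canonical basis} of $\Ud$, called the orthodox basis in \cite{We1}. Quiver Hecke algebras give one for $\f$ in the same way. Our results are as follows.
\begin{itemize}
\item Let $\ell$ be any power of $p$. Then $K_\ell$ and $\dot K_\ell$ are spanned by $p$-canonical basis vectors, namely, those whose labels lie outside the image of Kashiwara's $\ell$-fold dilation of the crystal. These ideals are the kernels of $\Fr$. See Corollaries~\ref{halfbasis} and \ref{wholebasis}.
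\item Let $\ell=p$, and let $z$ be the derivation of $\UU$ which differentiates dots. After adjoining divided powers, the Tate cohomology $\ker z/\im z^{p-1}$ of $\UU$ is the Kac-Moody 2-category $\UU^*$ of the target, with degrees multiplied by $p^2$. This gives a full and essentially surjective 2-functor lifting $\Fr$. See Theorem~\ref{whole} and Corollary~\ref{lift}.
\item The first result is sharp in two ways. For the Kronecker quiver, it fails whenever $\ell$ is not a power of $p$. Also, the surviving $p$-canonical basis vectors are mapped unitriangularly onto the $p$-canonical basis, but not always to basis vectors. See Examples~\ref{ex1} and \ref{ex2}.
\end{itemize}

The guiding idea comes from Brundan's theory of graded triangular bases \cite{B2}. There, an irreducible module is recovered from its lowest weight space, which is a module over a Cartan algebra. The recovery uses nothing but idempotents, so it commutes with any group scheme that fixes them. We apply this to the Frobenius kernels of the group of translations $x\mapsto x+t$. The question of which irreducibles are translation equivariant then descends to algebras of symmetric polynomials, where it becomes the vanishing of some binomial coefficients.

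Two limitations should be stated. Our 2-functor is constructed only for $\ell=p$. Its domain is the 2-category of $z$-invariant 2-morphisms, whose split Grothendieck ring maps onto $\Ud$ but is in general larger.

We end the introduction with some comments on earlier work.
\begin{itemize}
\item The idea that strings of thickness $p$ should satisfy the relations of thin strings in cohomology, with a $p$th power as the new dot, is due to Qi \cite{Qi}. He works with derived categories for the degree $2$ differential of \cite{KQ,EQ1}. We use a differential of degree $-2$, and the two constructions differ even for $\mathfrak{sl}_2$.
\item The derivation $z$ is the lowering operator of Elias and Qi \cite{EQ2}; see \cite{GL} for simply-laced 2-categories. Translation of dots also provides the spectral parameters in \cite{KKK}.
\item The triangularity of $\Fr$ with respect to the canonical basis is due to Baumann \cite{Ba}. The new point here is exact vanishing. It is special to characteristic $p$, where the basis can differ from the canonical one \cite{Wi}.
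\item Passing to invariants modulo traces imitates the Brauer construction in modular representation theory, and Smith theory for sheaves \cite{Tr}.
\end{itemize}

\section{Translations and equivariant modules}

All vector spaces, algebras and modules are $\Z$-graded, and $\dim_q$ denotes graded dimension. Until the last section, $\ell>1$ is a power of $p$.

Let $G$ be the additive group, with coordinate $t$ of degree $2$. Let $G_\ell$ be its subgroup scheme $t^\ell=0$. An action of $G_\ell$ is a family of operators $z_k\:(0\leq k<\ell)$ of degree $-2k$, such that $z_0=1$ and $z_jz_k=\binom{j+k}{j}z_{j+k}$. The right hand side is zero if $j+k\geq\ell$. On a tensor product, $z_k$ acts as $\sum_j z_j\otimes z_{k-j}$. If $G_\ell$ acts on an algebra $A$, an {\em equivariant} $A$-module is one with a $G_\ell$-action satisfying $z_k(av)=\sum_j z_j(a)z_{k-j}(v)$. We write $z:=z_1$. Since the operators lower degree, any vector of lowest degree is invariant.

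\begin{lemma}\label{head}
Let $G_\ell$ act on a locally unital algebra $A$, and let $e\in A$ be an invariant idempotent. Let $V$ be an equivariant module generated by $eV$, with $eV$ irreducible over $eAe$. Then $V$ has a unique irreducible quotient, and this quotient is equivariant.
\end{lemma}

\begin{proof}
A submodule meeting $eV$ non-trivially is all of $V$. So the unique maximal submodule is $N:=\{v\:|\:eAv=0\}$. For $a\in A$, we have
$$
a\,z_k(v)=\sum_{j=0}^k(-1)^jz_{k-j}\big(z_j(a)v\big).
$$
If $v\in N$, then $e$ kills every term on the right. Hence $z_k(v)\in N$.
\end{proof}

Suppose that $A$ has a graded triangular basis \cite[Def.~1.1]{B2}. To each element $\omega$ of its weight poset is attached an idempotent $e_\omega$. Let $A_{\geq\omega}$ be the quotient of $A$ by the ideal generated by all $e_{\omega'}$ with $\omega'\not\geq\omega$. The {\em Cartan algebra} is $A_\omega:=e_\omega A_{\geq\omega}e_\omega$. For an irreducible $A_\omega$-module $L$, the proper standard module $A_{\geq\omega}e_\omega\otimes_{A_\omega}L$ has an irreducible head with lowest weight $\omega$ and $\omega$-weight space $L$. Up to shift, every irreducible $A$-module arises exactly once in this way \cite[Th.~4.3]{B2}.

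\begin{corollary}\label{triangular}
Suppose that $G_\ell$ acts on $A$ fixing the distinguished idempotents. If $L$ is an equivariant irreducible $A_\omega$-module, then the corresponding irreducible $A$-module is equivariant.
\end{corollary}

\begin{proof}
An ideal generated by invariant idempotents is stable. So $G_\ell$ acts on $A_{\geq\omega}$, on $A_\omega$ and on the proper standard module. Now apply Lemma~\ref{head}.
\end{proof}

Two families of polynomial algebras with $G$-actions will occur. The first is the algebra $\Sym_n=\kk[e_1,\dots,e_n]$ of symmetric polynomials in $x_1,\dots,x_n$, with the action $x_r\mapsto x_r+t$. The second is $\Pi(n):=\kk[b_1,b_2,\dots]$ for $n\geq0$, with $\deg b_j=2j$. The actions are
\begin{equation}\label{actions}
z_k(e_j)=\binom{n-j+k}{k}e_{j-k},\qquad z_k(b_j)=\binom{n-1+j}{k}b_{j-k}.
\end{equation}
Here $e_0=b_0=1$, and generators with negative index are zero.

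\begin{lemma}\label{orbit}
Let $S$ be $\Sym_n$ or $\Pi(n)$, and let $S_+$ be its augmentation ideal.
\begin{enumerate}
\item If $\ell\mid n$, then $S_+$ is stable under $G_\ell$.
\item If $\ell\nmid n$, then $\dim_qV=0$ in $\OO_\ell$ for every finite-dimensional $G_\ell$-equivariant $S$-module $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $o:S\to\kk[t]/(t^\ell)$ by sending $f$ to $\sum_kc_kt^k$, where $c_k$ is the constant term of $z_k(f)$. This is an equivariant graded algebra homomorphism. By \eqref{actions}, $\sum_jo(e_j)=(1+t)^n$ and $\sum_jo(b_j)=(1-t)^{-n}$. If $\ell\mid n$, it follows that $S_+=\ker o$, proving (1).

Otherwise, let $m<\ell$ be the largest power of $p$ dividing $n$. The image of $o$ is $\kk[u]/(u^d)$, where $u:=t^m$ and $d:=\ell/m$. Filtering $V$ by the powers of $\ker o$, we may assume that $V$ is an equivariant module over this image. Then
$$
z_{km}(uv)=uz_{km}(v)+z_{(k-1)m}(v)\qquad(0<k<d).
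$$
So $uv=0$ implies $v=(-u)^{d-1}z_{(d-1)m}(v)$. Thus $V$ is free over $\kk[u]/(u^d)$. Its graded dimension is therefore a multiple of $(1-q^{2\ell})/(1-q^{2m})$, which is divisible by $\phi_\ell(q^2)$.
\end{proof}

A $G_p$-module $V$ is a graded module over $\kk[z]/(z^p)$. Its {\em Tate cohomology} is $\Tate(V):=\ker z/\im z^{p-1}$. We use the following standard facts. The functor $\Tate$ is half exact, and $\Tate(V)=0$ if and only if $V$ is free. The tensor product of a free module with any module is free. Finally, $V$ is free if it has an operator $u$ with $zu-uz=1$, since then $z^{p-1}u^{p-1}v=-v$ for $v\in\ker z$.

The next lemma is of a well-known type; compare \cite{EQ1,Qi}.

\begin{lemma}\label{tate}
Let $S$ be $\Sym_n$ or $\Pi(n)$ with $p\mid n$, and denote its generators by $c_j$.
\begin{enumerate}
\item Let $W$ be the span of $c_{j-p+1},\dots,c_j$, where $p\mid j$. The symmetric power $S^dW$ is a free $G_p$-module if $p\nmid d$. If $p\mid d$, it is the direct sum of $\kk c_j^d$ and a free module.
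\item The algebra $S$ is the direct sum of $\kk[c_p^p,c_{2p}^p,\dots]$ and a free module. The homomorphism $\delta$ which sets $c_j=0$ for $p\nmid j$ induces an isomorphism $\Tate(S)\cong\kk[c_p^p,c_{2p}^p,\dots]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{actions}, $z(c_j)=\pm(j-1)c_{j-1}$. So $W$ is free of rank one. For $0<k<p$, the module $\bigwedge^kW$ is a summand of $W^{\otimes k}$, hence it is free. For $d>0$, the Koszul complex
$$
0\to{\textstyle\bigwedge^pW}\otimes S^{d-p}W\to\cdots\to W\otimes S^{d-1}W\to S^dW\to0
$$
is exact, and its $p-1$ middle terms are free. The $(p-1)$th cosyzygy of $\kk$ is one-dimensional. By induction, $S^dW$ is free if $p\nmid d$, and it is the sum of a line and a free module otherwise. In the latter case, $c_j^d$ is invariant and of top degree, so it may be taken to span the line. This proves (1). Part (2) follows on taking tensor products, since $\delta\circ z=0$.
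\end{proof}

\section{Irreducible modules for quiver Hecke algebras}\label{klr}

Let $m_{ij}$ be the number of arrows from $i$ to $j$. The quiver Hecke algebra $R$ of \cite{KL1,KL2,Rou} is generated by idempotents $1_\bi$ for words $\bi=i_1\cdots i_n$, dots $x_k$ and crossings $\tau_k$. It acts faithfully on $\Pol:=\bigoplus_\bi\kk[x_1,\dots,x_n]1_\bi$, with dots acting by multiplication and
\begin{equation}\label{polrep}
\tau_k(f1_\bi)=
\begin{cases}
\dfrac{f-s_kf}{x_k-x_{k+1}}1_\bi&\text{if }i_k=i_{k+1},\\[3mm]
s_k\big((x_k-x_{k+1})^{m_{i_ki_{k+1}}}f\big)1_{s_k\bi}&\text{otherwise.}
\end{cases}
\end{equation}
These operators commute with translation. So $G$ acts on $R$ by $x_k\mapsto x_k+t$, fixing all $1_\bi$ and $\tau_k$, and $\Pol$ is equivariant. The induction product $\circ$ of equivariant modules is equivariant.

We view $R$ as a monoidal category with objects $E_\bi$ and $\Hom(E_\bi,E_\bj)=1_\bj R1_\bi$. The split Grothendieck ring of its graded Karoubi envelope is $\f$. The divided power $E_i^{(a)}$ is the joint kernel of $\tau_1,\dots,\tau_{a-1}$ on $E_i^a$. It is a direct summand, shifted so that $E_i^a\cong[a]^!E_i^{(a)}$. We use the same symbol for a monomial and for the corresponding product of divided powers.

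An $R$-module $V$ can be evaluated on a monomial $M$. Up to shift, $V(M)$ is the subspace of a word space of $V$ killed by the crossings internal to the factors of $M$. Similarly, $\Hom(M,M')$ consists of the maps between the underlying words that are killed on the left by the internal crossings of $M'$, modulo the sums of maps $f\tau_k$ with $\tau_k$ internal to $M$. All of these conditions are invariant. Hence $G$ acts on the spaces $\Hom(M,M')$, compatibly with both compositions. If $V$ is equivariant and $M$ has a factor $E_i^{(a)}$, then $V(M)$ is an equivariant $\Sym_a$-module.

We recall the classification of irreducible modules from \cite[\S3.2]{KL1} and \cite{LV}. Up to shift, they are the finite-dimensional modules $L(b)$ indexed by Kashiwara's crystal $\B=B(\infty)$. The irreducible module $L(i^a)$ for the nil-Hecke algebra is a shift of $\kk[x_1,\dots,x_a]/(\Sym_{a,+})$. Suppose that $a=\varepsilon_i(b)$ and $b'=\tilde e_i^ab$. Let $e$ be the sum of the idempotents $1_\bi$ of the weight of $b$ for which $\bi$ begins with $i^a$. Then
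\begin{equation}\label{crystal}
e\big(L(i^a)\circ L(b')\big)=L(i^a)\boxtimes L(b'),
\end{equation}
and $L(b)$ is the head of $L(i^a)\circ L(b')$ up to shift.

Fix a sequence $i_1,i_2,\dots$ containing each vertex infinitely often. The {\em string} of $b$ is the sequence $a_1=\varepsilon_{i_1}(b)$, $a_2=\varepsilon_{i_2}(\tilde e_{i_1}^{a_1}b)$, and so on. Order the elements of each weight lexicographically by their strings, and put $M(b):=E_{i_1}^{(a_1)}E_{i_2}^{(a_2)}\cdots$. Then $L(b)(M(b))=\kk$, and $L(c)(M(b))=0$ for $c<b$. Let $P(b)\in\f$ be the $p$-canonical basis vector dual to $L(b)$. Thus, for any monomial $M$,
\begin{equation}\label{expand}
M=\sum_c\dim_qL(c)(M)\,P(c),\qquad M(b)=P(b)+\sum_{c>b}(*)P(c).
\end{equation}

Kashiwara \cite{Ka} constructed an injection $S_\ell:\B\to\B$ which fixes the highest element and satisfies $S_\ell\tilde f_i=\tilde f_i^\ell S_\ell$ and $\varepsilon_iS_\ell=\ell\varepsilon_i$. It multiplies strings by $\ell$. We call the elements of its image {\em $\ell$-divisible}. So $b$ is $\ell$-divisible if and only if $M(b)$ is.

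\begin{theorem}[Equivariant irreducibles]\label{equivariant}
For $b\in\B$, the following are equivalent:
\begin{enumerate}
\item $b$ is $\ell$-divisible;
\item $L(b)$ admits a $G_\ell$-equivariant structure;
\item $\dim_qL(b)(M)=0$ in $\OO_\ell$ for every monomial $M$ that is not $\ell$-divisible.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove (1)$\Rightarrow$(2) by induction on height, the case of height zero being trivial. Choose $i$ with $a:=\varepsilon_i(b)>0$. Then $\ell\mid a$, and $b':=\tilde e_i^ab$ is $\ell$-divisible. The module $L(i^a)$ is equivariant by Lemma~\ref{orbit}(1), and $L(b')$ is equivariant by induction. In view of \eqref{crystal}, Lemma~\ref{head} applies to $L(i^a)\circ L(b')$. This gives (2).

For (2)$\Rightarrow$(3), choose a factor $E_i^{(a)}$ of $M$ with $\ell\nmid a$, and apply Lemma~\ref{orbit}(2) to the $\Sym_a$-module $L(b)(M)$. For (3)$\Rightarrow$(1), take $M=M(b)$.
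\end{proof}

\begin{corollary}[The Frobenius kernel]\label{halfbasis}
The ideal $K_\ell$ has basis $\{P(b)\:|\:b\in\B\setminus S_\ell\B\}$. The images of the monomials $M(S_\ell b)$ form a basis of the quotient by $K_\ell$. Whenever $\Fr$ is defined, its kernel is $K_\ell$, and
$$
\Fr(P(S_\ell b))=P(b)+\sum_{c>b}(*)P(c).
$$
\end{corollary}

\begin{proof}
By Theorem~\ref{equivariant}(3) and \eqref{expand}, every non-divisible monomial is an $\OO_\ell$-linear combination of the $P(c)$ with $c\notin S_\ell\B$. This applies in particular to $M(b)$ for $b\notin S_\ell\B$. The resulting matrix is unitriangular. Inverting it shows that $P(b)\in K_\ell$ for all such $b$, which proves the first assertion.

Modulo $K_\ell$, the vectors $M(S_\ell b)$ and $P(S_\ell b)$ are related by a unitriangular matrix. The other assertions follow, because $\Fr(M(S_\ell b))=M(b)$ and the $M(b)$ form a basis.
\end{proof}

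\section{Standardization and the modified form}\label{modified}

We use Rouquier's presentation of $\UU$, as in \cite[Def.~1.1]{B1}. The generating 2-morphisms are the upward dots and crossings $x$ and $\tau$, and the rightward cups and caps $\eta:1_\lambda\to F_iE_i1_\lambda$ and $\varepsilon:E_iF_i1_\lambda\to1_\lambda$. They satisfy the relations of $R$ and the adjunction relations. Let $\sigma:E_jF_i1_\lambda\to F_iE_j1_\lambda$ be the mate of $\tau$. One requires $\sigma$ to be invertible for $i\neq j$. For $i=j$ and $n:=\langle h_i,\lambda\rangle\geq0$, one requires that
\begin{equation}\label{inversion}
\big(\sigma,\varepsilon,\varepsilon x,\dots,\varepsilon x^{n-1}\big):E_iF_i1_\lambda\to F_iE_i1_\lambda\oplus1_\lambda^{\oplus n}
\end{equation}
is invertible. For $n\leq0$, there is a similar relation involving $\eta$.

By \cite{B1}, this is the 2-category of Khovanov and Lauda. In particular, it has leftward cups and caps giving a second adjunction. It is non-degenerate \cite{We2}, and the split Grothendieck ring of its graded Karoubi envelope is $\Ud$ \cite{KL3}. Non-degeneracy gives
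\begin{equation}\label{upward}
\Hom(E_\bi1_\lambda,E_\bj1_\lambda)\cong1_\bj R1_\bi\otimes\Pi_\lambda,
\end{equation}
where $\Pi_\lambda:=\End(1_\lambda)$ is the polynomial algebra of bubbles.

The substitution $x\mapsto x+t$, fixing $\tau$, $\eta$ and $\varepsilon$, changes \eqref{inversion} and its companion by unitriangular matrices. So it defines an action of $G$ on $\UU$. The leftward cups and caps are invariant, as they have lowest degree in their morphism spaces. Just as in Section~\ref{klr}, the action extends to 2-morphisms between monomials.

For each $i$, put $n_i:=|\langle h_i,\lambda\rangle|$. Orient an $i$-colored bubble so that it has degree zero when it carries $n_i-1$ dots; either orientation will do if $n_i=0$. Let $b_{i,j}$ be this bubble with $n_i-1+j$ dots, rescaled so that $b_{i,0}=1$. The elements $b_{i,j}\:(j\geq1)$ freely generate $\Pi_\lambda$, and they transform as in \eqref{actions}. Hence
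\begin{equation}\label{bubbles}
\Pi_\lambda\cong\bigotimes_{i\in I}\Pi(n_i)
\end{equation}
equivariantly.

Now fix weights $\lambda$ and $\mu$. Let $A$ be the path algebra of the category of 1-morphisms from $\lambda$ to $\mu$, whose distinguished idempotents are indexed by words in the $E_i$ and $F_i$. The diagram basis of \cite{KL3} is a graded triangular basis for $A$; see also \cite[\S6]{BWW}. The special words are the $F_\bi E_\bj1_\lambda$. The weight poset consists of the pairs $(\alpha,\beta)$ of non-negative elements of the root lattice with $\beta-\alpha=\mu-\lambda$, ordered componentwise. The Cartan algebras are
$$
A_{(\alpha,\beta)}\cong R_\alpha\otimes R_\beta\otimes\Pi_\lambda.
$$
Here $R_\alpha$ is the weight $\alpha$ part of $R$, and downward diagrams are identified with $R^{\mathrm{op}}\cong R$ by taking mates. These isomorphisms are equivariant.

Consequently, the irreducible modules for all of the algebras $A$ are indexed by $\dot\B:=\B\times\B\times X$. For $y=(b,b',\lambda)$, the module $L(y)$ has lowest weight space $L(b)\boxtimes L(b')\boxtimes\kk$. Let $P(y)$ be the corresponding $p$-canonical basis vector of $\Ud$. Let $M(y)$ be the product of the monomial in the $F_i$ dual to $M(b)$ with $M(b')1_\lambda$. Looking at lowest weight spaces, we see that
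\begin{equation}\label{expand2}
M(y)=P(y)+\sum_{y'>y}(*)P(y').
\end{equation}
Here $y'>y$ means that $y'$ has a smaller lowest weight, or that it has the same one and is larger in the product of the orders on $\B$. There are finitely many such $y'$.

We call $y$ {\em $\ell$-divisible} if $b$ and $b'$ are $\ell$-divisible and $\lambda\in X^*$. This is equivalent to $M(y)$ being $\ell$-divisible.

\begin{theorem}\label{equivariant2}
Theorem~\ref{equivariant} holds for the modules $L(y)\:(y\in\dot\B)$ and monomials in $\Ud$.
\end{theorem}

\begin{proof}
If $y$ is $\ell$-divisible, then $L(b)\boxtimes L(b')\boxtimes\kk$ is equivariant by Theorem~\ref{equivariant}, \eqref{bubbles} and Lemma~\ref{orbit}(1). So $L(y)$ is equivariant by Corollary~\ref{triangular}.

Suppose that $L(y)$ is equivariant and $M$ is not $\ell$-divisible. The space $L(y)(M)$ is finite-dimensional \cite[\S2]{B2}. It is an equivariant module either over some $\Sym_a$ with $\ell\nmid a$, or over some $\Pi(n_i)$ with $\ell\nmid n_i$. So Lemma~\ref{orbit}(2) gives (3). Finally, (3)$\Rightarrow$(1) follows by taking $M=M(y)$.
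\end{proof}

\begin{corollary}\label{wholebasis}
The ideal $\dot K_\ell$ has a basis consisting of the $P(y)$ for which $y$ is not $\ell$-divisible. The $\ell$-divisible monomials $M(y)$ give a basis of the quotient. Whenever $\Fr$ is defined, its kernel is $\dot K_\ell$, and it maps the remaining $P(y)$ unitriangularly onto the $p$-canonical basis.
\end{corollary}

\begin{proof}
Repeat the proof of Corollary~\ref{halfbasis}, using \eqref{expand2}.
\end{proof}

\section{Tate cohomology of quiver Hecke algebras}

In this section and the next, $\ell=p$. The operator $z^{p-1}$ is linear over $z$-invariants. So its image is an ideal in the category of invariant morphisms between monomials, for both compositions. We call the morphisms in this ideal {\em null}. A monomial is null if its identity morphism is null. The quotient category has morphism spaces $\Tate\Hom(M,M')$.

\begin{lemma}\label{null}
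A monomial that is not $p$-divisible is null, both in $R$ and in $\UU$.
\end{lemma}

\begin{proof}
It has an endomorphism $u$ with $z(u)=1$. This is a multiple of $e_1$ on a factor whose exponent is prime to $p$, or a multiple of a bubble $b_{i,1}$. Then $z^{p-1}(u^{p-1})=-1$.
\end{proof}

For a word $\bi$, let $E_{p\bi}:=E_{i_1}^{(p)}\cdots E_{i_n}^{(p)}$. The {\em thick dot} is the endomorphism $e_p^p$ of $E_i^{(p)}$. The {\em thick crossing} $E_i^{(p)}E_j^{(p)}\to E_j^{(p)}E_i^{(p)}$ is induced by the product of $p^2$ crossings which interchanges the two blocks of strings. Both are $z$-invariant.

\begin{theorem}\label{half}
Sending dots and crossings to thick dots and thick crossings defines isomorphisms
$$
1_\bj R1_\bi\stackrel{\sim}{\longrightarrow}\Tate\Hom(E_{p\bi},E_{p\bj}).
$$
They respect both compositions and multiply degrees by $p^2$.
\end{theorem}

\begin{proof}
First we bound the size of the right hand side. Up to shift, the module $\Hom(E_{p\bi},-)$ is $\Pol_p\circ\cdots\circ\Pol_p$, where $\Pol_a$ is the polynomial module for the nil-Hecke algebra of rank $a$ and the appropriate color. Restrict this module to the parabolic subalgebra determined by $E_{p\bj}$.

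By the Mackey theorem \cite[Prop.~2.18]{KL1}, the restriction has a filtration indexed by matrices $(c_{rs})$ of non-negative integers. Their row and column sums are $p$, and $c_{rs}=0$ unless $j_r=i_s$. The corresponding section is a shift of
$$
(\Pol_{c_{11}}\circ\cdots\circ\Pol_{c_{1n}})\boxtimes\cdots\boxtimes(\Pol_{c_{n1}}\circ\cdots\circ\Pol_{c_{nn}}).
$$
The filtration and these identifications are defined by products of crossings, so they are equivariant. Evaluating on $E_{p\bj}$, which is exact, gives a filtration of $\Hom(E_{p\bi},E_{p\bj})$.

Suppose that some entry satisfies $0<c_{rs}<p$. Multiplication by $e_1/c_{rs}$ on $\Pol_{c_{rs}}$ gives an operator $u$ on the section with $zu-uz=1$. So this section is free. Otherwise, the matrix is $p$ times the matrix of a permutation $w$ with $w\bi=\bj$. The section is then $\Sym_p^{\otimes n}$, shifted by $p^2\deg(\tau_w1_\bi)$. Lemma~\ref{tate} and half exactness give
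\begin{equation}\label{bound}
\dim_q\Tate\Hom(E_{p\bi},E_{p\bj})\leq\sum_{w\bi=\bj}\frac{q^{p^2\deg(\tau_w1_\bi)}}{(1-q^{2p^2})^n}.
\end{equation}
The right hand side is $\dim_q1_\bj R1_\bi$ with $q$ replaced by $q^{p^2}$.

Next, the Tate cohomology of the morphism spaces acts on the spaces
$$
\Tate(\Pol(E_{p\bi}))=\Tate(\Sym_p^{\otimes n})=\kk[Y_1,\dots,Y_n].
$$
Here $Y_k$ is the class of $e_p^p$ in the $k$th factor. By Lemma~\ref{tate}(2), the class of an invariant polynomial is found by setting all of the variables in the $k$th block equal to $y_k$ and writing $Y_k=y_k^{p^2}$. We claim that thick dots and crossings act on these spaces by the formulae \eqref{polrep}. This is clear for dots.

A thick crossing of different colors multiplies by $\prod_{r,s}(x_r-x_s)^{m_{i_ki_{k+1}}}$ and then interchanges the blocks. The product is over $r$ in the $k$th block and $s$ in the next one. Its class is $(Y_k-Y_{k+1})^{m_{i_ki_{k+1}}}$, as required.

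A thick crossing of equal colors is a Demazure operator, so it is linear over $\Sym_{2p}$ and over the other tensor factors. The invariants $e_p^p,e_{2p}^p\in\Sym_{2p}$ have classes $Y_k+Y_{k+1}$ and $Y_kY_{k+1}$. So the induced operator is linear over the polynomials symmetric in $Y_k$ and $Y_{k+1}$. It kills $1$. It sends $Y_k$ to $1$, because the longest Demazure operator in $2p$ variables sends $x_1^{2p-1}x_2^{2p-2}\cdots x_{2p-1}$ to $1$. These properties characterize the operator in \eqref{polrep}, proving the claim.

Thus the image of the action contains $R$, acting in its faithful representation. By \eqref{bound}, the action is faithful and its image is exactly $R$.
\end{proof}

\begin{corollary}\label{divided}
The object $E_i^{(pn)}$ is a summand of a shift of $(E_i^{(p)})^n$ by $z$-invariant maps. It corresponds to $E_i^{(n)}$ under Theorem~\ref{half}.
\end{corollary}

\begin{proof}
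The inclusion is invariant. A retraction is given by placing $n-k$ thick dots on the $k$th factor, then applying the thick crossings in a reduced word for the longest element $w_0\in S_n$. The resulting idempotent corresponds to $\tau_{w_0}x_1^{n-1}\cdots x_{n-1}$, whose image is $E_i^{(n)}$ up to the usual shift. That shift is $n(n-1)/2$, and the one for $E_i^{(pn)}$ is $p^2$ times as large.
\end{proof}

\section{The Frobenius 2-functor}

We need two results from the thick calculus of Khovanov, Lauda, Mackaay and Sto\v si\'c, applied to a single color $i$. The splits, merges, and thick cups and caps in these statements are all invariant, since they have lowest degree in their morphism spaces.
\begin{itemize}
\item[(T1)] \cite[\S5]{KLMS}. Suppose that $n:=\langle h_i,\lambda\rangle\geq0$. For $0\leq j\leq p$, let $V_j\subset\Sym_j$ consist of the polynomials of degree $\leq n-j$ in each variable, with $V_j=0$ if $j>n$. For $f\in V_j$, define
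$$
\pi_j(f):E_i^{(p)}F_i^{(p)}1_\lambda\to F_i^{(p-j)}E_i^{(p-j)}1_\lambda
$$
as follows. Split off a string of thickness $j$ from each factor, join these by a cap decorated with $f$, and cross the remaining two strings. As $j$ varies and $f$ runs over the Schur polynomials in $V_j$, these maps are the components of an isomorphism onto a direct sum.
\item[(T2)] \cite[\S4]{KLMS}. Consider a bubble of thickness $p$, oriented like the $b_{i,j}$ and decorated with $e_p^{n_i-p+d}$, where $d\geq p$. It is a non-zero multiple of $\det(b_{i,d-r+s})_{1\leq r,s\leq p}$.
\end{itemize}
The maps in (T1) are the vertical reflections of the inclusion maps of \cite{KLMS}. There is a companion statement for $n\leq0$, obtained by applying the Chevalley involution.

Let $\Tate\UU$ be the graded 2-category whose 1-morphisms are the monomials, with 2-morphism spaces $\Tate\Hom(M,M')$. Let $\UU^*$ be the Kac-Moody 2-category for the same quiver and the datum $(X^*,p\alpha_i,h_i/p)$.

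\begin{theorem}[Tate cohomology of $\UU$]\label{whole}
There is a 2-functor $\Phi:\UU^*\to\Tate\UU$ defined on objects and 1-morphisms by
$$
\lambda\mapsto\lambda,\qquad E_i\mapsto E_i^{(p)},\qquad F_i\mapsto F_i^{(p)},
$$
and sending $x$, $\tau$, $\eta$ and $\varepsilon$ to their thick versions. It multiplies degrees by $p^2$, and it is bijective on every space of 2-morphisms.
\end{theorem}

\begin{proof}
The relations of $R$ hold by Theorem~\ref{half}. The adjunction relations hold for thick cups and caps already in $\UU$. For $i\neq j$, the thick crossing is a direct summand of the crossing of $p$ strings with $p$ strings. So its mate is a direct summand of a composite of the isomorphisms $\sigma$. Hence $\Phi(\sigma)$ is invertible.

Now consider \eqref{inversion}, with $\langle h_i,\lambda\rangle=pm\geq0$. Each $V_j$ is stable under translation, and $f\mapsto\pi_j(f)$ is equivariant. So (T1) is an invariant isomorphism
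$$
E_i^{(p)}F_i^{(p)}1_\lambda\stackrel{\sim}{\longrightarrow}\bigoplus_{j=0}^pV_j^*\otimes F_i^{(p-j)}E_i^{(p-j)}1_\lambda,
$$
where we temporarily allow multiplicity spaces on which $z$ acts. Its inverse is invariant too.

The summands with $0<j<p$ are null by Lemma~\ref{null}. The component with $j=0$ is $\Phi(\sigma)$. The space $V_p$ consists of the polynomials in $e_1,\dots,e_p$ of total degree at most $p(m-1)$. By Lemma~\ref{tate}(1), it is the direct sum of a free module and the span of the $e_p^{pk}$ for $0\leq k<m$. The free module contributes a null summand, and $\pi_p(e_p^{pk})=\Phi(\varepsilon x^k)$. So $\Phi$ takes \eqref{inversion} to an isomorphism. The case $m\leq0$ is the same, using the companion of (T1). This constructs $\Phi$.

It remains to prove bijectivity on $\Hom(M,M')$ for words $M$ and $M'$. Every word has duals on both sides, and $\Phi$ preserves dualities. So we may assume that $M=1_\lambda$. The inversion relations interchange adjacent letters $E_j$ and $F_i$, at the cost of adding shorter words to one side. By induction on length, we may therefore assume that $M'=F_\bi E_\bj1_\lambda$. One more adjunction reduces us to the spaces \eqref{upward}.

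By \eqref{upward}, \eqref{bubbles} and Lemma~\ref{tate}(2),
$$
\Tate\Hom(E_{p\bi}1_\lambda,E_{p\bj}1_\lambda)\cong\Tate\Hom_R(E_{p\bi},E_{p\bj})\otimes\kk\big[b_{i,pk}^p\:\big|\:i\in I,\ k\geq1\big].
$$
The first tensor factor is dealt with by Theorem~\ref{half}. So we must compute $\Phi$ on bubbles.

The image of a leftward cup or cap is non-zero, being part of an adjunction between 1-morphisms that are not null. It lies in the one-dimensional lowest degree component of its morphism space. Hence it is a non-zero multiple of the thick leftward cup or cap. The generator $b_{i,k}$ in $\UU^*$ carries $n_i/p-1+k$ dots. So, by (T2), its image is a non-zero multiple of the class of $\det(b_{i,pk-r+s})$. The homomorphism $\delta$ of Lemma~\ref{tate}(2) kills the off-diagonal entries of this matrix, so this class is $b_{i,pk}^p$. Thus $\Phi$ takes free generators to free generators.
\end{proof}

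Let $\UU^z$ be the 2-category obtained from the monomials and the $z$-invariant 2-morphisms by adjoining shifts, finite direct sums and images of degree zero idempotents. Each of its 1-morphisms $M$ has a class $[M]\in\Ud$, and these classes span $\Ud$. Let $\dot\UU^*$ be the graded Karoubi envelope of $\UU^*$, formed after multiplying all degrees by $p^2$. We adjoin to it a zero object for each $\lambda\in X\setminus X^*$.

\begin{corollary}[Categorification of quantum Frobenius]\label{lift}
There is a 2-functor $\FFr:\UU^z\to\dot\UU^*$ which is full and essentially surjective on morphism categories. It kills exactly the null 2-morphisms. It sends non-divisible monomials to zero and divides the exponents of the others by $p$. The map $\Fr:\OO_p\otimes\Ud\to\OO_p\otimes\Ud^*$ exists, and
$$
[\FFr(M)]=\Fr([M])
$$
for every 1-morphism $M$ of $\UU^z$. The same statements hold for $R$ and $\f$.
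\end{corollary}

\begin{proof}
Degree zero endomorphism algebras in $\UU^z$ are finite-dimensional. So idempotents lift modulo null 2-morphisms, and the quotient of $\UU^z$ by null 2-morphisms is Karoubian. By Lemma~\ref{null}, Corollary~\ref{divided} and its dual, every 1-morphism in this quotient is a summand of a sum of shifts of words in the $E_i^{(p)}$ and $F_i^{(p)}$. Theorem~\ref{whole} shows that the quotient is equivalent to $\dot\UU^*$. We let $\FFr$ be the projection followed by this equivalence.

Suppose that $M$ is null and $y\in\dot\B$ is $p$-divisible. Then $L(y)$ is equivariant by Theorem~\ref{equivariant2}, and $L(y)(M)$ is a free $G_p$-module. So its graded dimension vanishes in $\OO_p$. By Corollary~\ref{wholebasis}, it follows that $[M]\in\dot K_p$.

By the Krull-Schmidt theorem, the Grothendieck ring of $\dot\UU^*$ is the quotient of that of $\UU^z$ by the classes of null 1-morphisms. Hence there is a ring homomorphism
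$$
\kappa:\OO_p\otimes\Ud^*\to(\OO_p\otimes\Ud)/\dot K_p,\qquad[\FFr(M)]\mapsto[M].
$$
It multiplies the exponents of monomials by $p$. By Corollary~\ref{wholebasis}, it takes the basis of monomials $M(y)$ to a basis, so it is an isomorphism. The projection followed by $\kappa^{-1}$ is $\Fr$. The proof for $R$ is the same, using Theorem~\ref{half} and Corollary~\ref{halfbasis}.
\end{proof}

\section{Two examples}

In this section, $\kk$ may have any characteristic and $\ell\geq2$ is arbitrary. Take the quiver with $m$ arrows from $i$ to $j$, and compute strings using the sequence $i,j,i,\dots$. The endomorphism algebra of $E_i^{(n)}E_j^{(n)}$ is $\Sym_n\otimes\Sym_n$. So this object is indecomposable, and it is $P(b_n)$ for the element $b_n=S_n(b_1)$ with string $(n,n)$.

\begin{lemma}\label{form}
Let $M:=E_i^{(a)}E_j^{(b)}E_i^{(n-a)}E_j^{(n-b)}$. Let $C:=H^*(\Gr(a,n)\times\Gr(b,n);\kk)$, with Chern roots $x_1,\dots,x_n$ and $y_1,\dots,y_n$. Up to shift,
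$$
L(b_n)(M)\cong eC,\qquad\text{where}\quad e:=\prod_{r>a,\ s\leq b}(x_r-y_s)^m.
$$
\end{lemma}

\begin{proof}
Put $P:=P(b_n)$. By the Mackey theorem, $\Hom(P,M)$ and $\Hom(M,P)$ are free of rank one over $\Pol(M)$. The first is generated by splitting then crossing, and the second by crossing then merging. By \eqref{polrep}, composition modulo $\End(P)_+$ is the pairing $(f,g)\mapsto\pm\int efg$, where $\int$ is the Poincar\'e trace on $C$. The space $L(b_n)(M)$ is the quotient of $\Hom(P,M)$ by the radical of this pairing, which is $C/\operatorname{Ann}(e)\cong eC$.
\end{proof}

\begin{example}\label{ex1}
Take $m=2$, $n=\ell$ and $a=b$. Then $e$ is the square of the class of the diagonal, which is $\pm\binom{\ell}{a}$ times the class of a point. If $\ell$ is not a power of the characteristic of $\kk$, there is some $0<a<\ell$ with $\binom{\ell}{a}\neq0$ in $\kk$. For this $a$, the monomial $M$ is not $\ell$-divisible, but the coefficient of $P(b_\ell)$ in $M$ is a unit. So $K_\ell$ is not the span of the non-divisible basis vectors. When $\Fr$ is defined, its kernel is not spanned by any set of basis vectors, since $\Fr(M)=0$ and $\Fr(P(b_\ell))\neq0$. In characteristic zero this happens for every $\ell\geq2$.
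\end{example}

\begin{example}\label{ex2}
Take $m=p=\ell=3$, and let
$$
M:=E_i^{(2)}E_jE_iE_j^{(2)},\qquad M':=E_i^{(6)}E_j^{(3)}E_i^{(3)}E_j^{(6)},
$$
so that $\Fr(M')=M$. For $M$, we have $C=\kk[x,y]/(x^3,y^3)$ and $e=(x-y)^3=0$. Thus $P(b_3)$ does not occur in $M$. We show that $P(b_9)$ has a non-zero coefficient in $M'$ over $\OO_3$. By the triangularity in Corollary~\ref{halfbasis}, it follows that $\Fr(P(S_3b))$ is not a multiple of a basis vector for some $b$.

For $M'$, rename the six variables occurring in $e$ as $x_r,y_s$ with $1\leq r,s\leq3$. Put $X_r:=x_r^3$ and $Y_s:=y_s^3$. Multiplication by the two Vandermonde determinants identifies $C$ with the span of the products of alternants in $\kk[x_r,y_s]/(x_r^9,y_s^9)$. This ring is free over $D:=\kk[X_r,Y_s]/(X_r^3,Y_s^3)$, with basis the monomials whose exponents are less than $3$. In $D$, we have
$$
e=g(X_1)g(X_2)g(X_3),\qquad g(T):=-\sigma_1T^2+\sigma_2T-\sigma_3,
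$$
where the $\sigma_k$ are the elementary symmetric polynomials in the $Y_s$. The coefficient of $X_1^2X_2^2X_3$ in $e$ is $\sigma_1^2\sigma_2\neq0$. So $e$ does not kill the product of the Vandermonde determinants, and $eC\neq0$.

Up to sign, the non-zero coefficients of $(X_1-X_2)g(X_1)g(X_2)$ are $\sigma_2^2-\sigma_1\sigma_3$, $\sigma_2\sigma_3$ and $\sigma_3^2$. Each of these is killed by every $\sigma_k$. Indeed, the only products of polynomial degree at most $6$ are $\sigma_1(\sigma_2^2-\sigma_1\sigma_3)$, $\sigma_2(\sigma_2^2-\sigma_1\sigma_3)$ and $\sigma_1\sigma_2\sigma_3$, and each is $3$ times a monomial symmetric polynomial. By symmetry, $e$ is killed by all differences $X_r-X_{r'}$ and $Y_s-Y_{s'}$.

If an alternant has two exponents that are congruent modulo $3$, then each of its coefficients over $D$ is a multiple of such a difference. So only alternants whose exponents have residues $0,1,2$ contribute to $eC$. Therefore $\dim_qeC$ is a power of $q$ times a non-zero polynomial in $q^6$ with non-negative coefficients. Since $q^6=1$ in $\OO_3$, it is non-zero there.
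\end{example}

\end{document}
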